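\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\norm}[1]{\lVert #1\rVert}
\def\co{\colon\thinspace}
\def\minus{\smallsetminus}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Non-orientable surfaces in products]{Non-orientable surfaces in products and the $\Z_2$-Thurston norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be any closed oriented $3$-manifold. We show that a smoothly embedded non-orientable surface in $M\times I$, of genus $h$ and normal Euler number $e$, satisfies $h-|e|/2\ge\norm a/3$, where $\norm a$ is the $\Z_2$-Thurston norm of its homology class. This can exceed the correction term bound of Levine, Ruberman and Strle by an arbitrarily large factor. We also show that the constant $1/3$ cannot be raised above $2/3$, and that the minimal genus in $M\times I$ can be smaller than the minimal genus in $M$ even for rational homology spheres. This disproves the non-orientable analogue of Gabai's theorem suggested by those authors.
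\end{abstract}
\maketitle

\section{Introduction}

A mod $2$ homology class $a$ in a closed oriented $3$-manifold $M$ may have only non-orientable representatives, and it is an old problem to find the simplest one. Write $F_h$ for the connected sum of $h$ projective planes, and call $h$ its genus. Bredon and Wood~\cite{BW} found the minimal genus when $M$ is a lens space. Levine, Ruberman and Strle~\cite{LRS} asked how much is gained by allowing a fourth dimension. Their main theorem concerns a smooth embedding of $F_h$, with normal Euler number $e$ and class $a\neq0$, in a homology cobordism from a rational homology sphere $M$. It states that
\begin{equation}\label{E:LRS}
h\ge2\Delta,\qquad |e|\le2h-4\Delta,\qquad e\equiv2h-4\Delta\pmod 4.
\end{equation}
Here $\Delta$ is the largest difference $d(M,\mathfrak s+\varphi)-d(M,\mathfrak s)$ of Heegaard Floer correction terms, and $\varphi$ is Poincar\'e dual to the Bockstein of $a$. By work of Ni and Wu~\cite{NW}, the genus $2\Delta$ is realized in $M$ itself when $M$ is a lens space, and more generally when $M$ is an L-space and $\varphi$ is dual to a Floer-simple knot.

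For integral classes, Gabai~\cite[Corollary 6.18]{Gabai} proved that singular surfaces in $M$ are no simpler than embedded ones, so nothing is gained in $M\times I$. The corresponding statement about singular surfaces fails mod $2$; see \cite[Section 7.4]{LRS} and the recent computations of Du and Zhao~\cite{DZ}. Levine, Ruberman and Strle nevertheless offered their results as evidence that \emph{the minimal genus of a non-orientable surface in $M\times I$ is always the minimal genus in $M$}. That would be the optimal form of the genus bound in \eqref{E:LRS} for products. We prove a version of it with a constant factor, and we show that some factor is necessary.

For a compact surface $S$ with components $S_j$, let $\chi_-(S)=\sum_j\max\{0,-\chi(S_j)\}$. The \emph{$\Z_2$-Thurston norm} $\norm a=\norm a_M$ of Jaco, Rubinstein and Tillmann~\cite{JRT} is the least value of $\chi_-(S)$ over closed embedded surfaces $S\subset M$ representing $a$. These surfaces may be disconnected, and may be orientable or not. All manifolds and embeddings in this paper are smooth. Our main result is proved in Section~\ref{S:proof}.

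\begin{thm}\label{T:main}
Let $M$ be a closed, connected, oriented $3$-manifold. Suppose that $F_h\subset M\times I$ represents $a\in H_2(M;\Z_2)$ and has normal Euler number $e$. Then
\[
h\ge\tfrac13\norm a\qquad\text{and}\qquad |e|\le2h-\tfrac23\norm a .
\]
\end{thm}

There is no hypothesis on the homology of $M$. For $M=S^3$ the theorem reduces to Massey's inequality $|e|\le2h$~\cite{Massey}. For a non-zero class in a rational homology sphere, let $h_3$ and $h_4$ be the minimal genera in $M$ and in $M\times I$, and let $b=\dim H_2(M;\Z_2)$. A norm-minimizing surface may be taken to have at most $b$ components, and tubing these together gives
\[
h_4\le h_3\le\norm a+2b\le3h_4+2b .
\]
The bound \eqref{E:LRS} remains the better one for lens spaces. In general, however, it gives no such control of $h_3$, and neither can any other bound that holds in all homology cobordisms.

\begin{cor}\label{C:cob}
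For every $k$ there is a rational homology sphere $M$, homology cobordant to $\RP^3$, such that every $F_h\subset M\times I$ representing the non-zero class satisfies $h-|e|/2\ge k$.
\end{cor}

These manifolds have $2\Delta=1$. As in \cite[Section 9]{LRS}, doubling the cobordism gives a homology cobordism from $M$ to itself in which the class is represented by $\RP^2$. So Theorem~\ref{T:main} does not extend from products to homology cobordisms.

Our second theorem shows that the fourth dimension does help.

\begin{thm}\label{T:example}
Let $m\ge1$.
\begin{enumerate}
\item There are a closed oriented $3$-manifold $M$ and an embedding $F_{4m+2}\subset M\times I$ with $e=0$ whose class satisfies $\norm a\ge6m$.
\item There are a rational homology sphere $M$ and an embedding $F_{5m+2}\subset M\times I$ with $e=0$ whose class satisfies $\norm a\ge7m$.
\end{enumerate}
\end{thm}

For instance, some class in a rational homology sphere has $h_4\le7$ and $h_3\ge9$. The two theorems together show that the least constant $c$ for which $\norm a\le c\,(h-|e|/2)$ always holds satisfies $3/2\le c\le3$. We have not determined its exact value.

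The proof of Theorem~\ref{T:main} uses no gauge theory. Its algebraic input is the matrix factorization model of Khovanov homology~\cite{KR1}, with the total differential studied by Rasmussen~\cite{Ras}. That a crossing then becomes equivalent to a virtual crossing is an idea found in~\cite{KR2}. The closest earlier work is that of Ballinger~\cite{Bal}, who used this complex to bound the non-orientable slice genus of knots in $S^3$; the existence of an isomorphism associated to a non-orientable band is his observation. What we add is a filtration that compares the degrees of maps with the Euler characteristics of surfaces embedded in $M$. It is motivated by Bar-Natan's cobordism category~\cite{BN1} and its skein module~\cite{AF}, and it allows us to extract an embedded surface from a non-zero map.

The plan of the paper is this. Section~\ref{S:prelim} contains cut-and-paste lemmas for the norm and a normal form for surfaces in $M\times I$. Section~\ref{S:mf} sets up the factorizations, and Section~\ref{S:cost} introduces the filtration and estimates it for each elementary cobordism. Theorem~\ref{T:main} and Corollary~\ref{C:cob} are proved in Section~\ref{S:proof}. Theorem~\ref{T:example} is proved in Section~\ref{S:example}, which depends only on Section~\ref{S:prelim}.

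\section{Topological preliminaries}\label{S:prelim}

The definition of the norm makes sense in a compact $3$-manifold with boundary, still using closed surfaces. By a \emph{compression} we mean surgery on a surface along a disk, whose boundary is allowed to be inessential. Compressing a closed surface, or discarding a null-homologous component, preserves its mod $2$ class and does not increase $\chi_-$.

\subsection{The norm under gluing}

\begin{lemma}\label{L:double}
Let $N$ be a compact oriented $3$-manifold with double $DN$, and let $a\in H_2(N;\Z_2)$. Then $\norm a_{DN}\ge\norm a_N$.
\end{lemma}

\begin{proof}
Let $S\subset DN$ represent $a$ and be transverse to $\partial N$. Folding $DN$ onto $N$ gives two properly embedded surfaces with a common boundary. Move one of them so that the boundaries are disjoint and parallel and the surfaces are transverse. Join the boundaries by thin annuli, and push the result into the interior. We get an immersion $f\co S\to N$ representing $a$ whose only singularities are double circles, each with two preimage circles.

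Since $N$ is orientable, a tubular neighborhood of a double circle meets $f(S)$ in a bundle of crosses whose monodromy is trivial or a half turn. The two sheets are accordingly both annuli or both M\"obius bands. In either case the crosses can be smoothed consistently, without changing the mod $2$ class. Remove all these sheets from $S$, and call the remaining components pieces.

Suppose some piece $E$ is a disk. If the sheets at the adjacent double circle are annuli, replace the one not attached to $E$ by two parallel copies of $E$. This is a compression. If they are M\"obius bands, smooth the double circle. This deletes a projective plane from $S$ and replaces a M\"obius band by a disk. Either operation removes a double circle and does not increase $\chi_-$.

We may therefore assume that no piece is a disk. Now smooth all double circles. The affected components, before and after, are assembled along circles from annuli, M\"obius bands and the same pieces, all with $\chi\le0$. Hence $\chi_-$ is unchanged.
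\end{proof}

Let $J_n$ be the connected sum of $n\ge1$ square knots, and let $P_n$ be its exterior.

\begin{lemma}\label{L:splice}
Let $E$ be a compact oriented $3$-manifold whose boundary is an incompressible torus $T$, and let $M=E\cup_TP_n$, with any gluing. If $\norm a_M<2n-3$, then $a$ has a norm-minimizing representative contained in $E$.
\end{lemma}

\begin{proof}
Write $P=P_n$. Take a norm-minimizing surface $S$, and compress it until it meets $T$ in parallel essential circles. No component of $S\cap E$ or $S\cap P$ is a disk, so $\chi_-(S)=\chi_-(S\cap E)+\chi_-(S\cap P)$. If the number of circles is even, replace $S\cap P$ by disjoint annuli in $T$. This preserves the class, because $H_2(P;\Z_2)=0$, and gives the required surface.

Otherwise some component $S_0$ of $S\cap P$ has an odd number of boundary circles, and so is dual to the generator of $H^1(P;\Z_2)$. Let $\cL$ be the local system on $P$ with fiber $\Z_3$ on which a meridian acts by $-1$. It is trivial on $P\minus S_0$. The group $H_1(P;\cL)$ is the first $\Z_3$-homology of the double branched cover of $J_n$, which has dimension $2n$. By the Thom isomorphism, with coefficients in either $\cL$ or $\Z_3$, the groups $H_1(P,P\minus S_0)$ and $H_2(P,P\minus S_0)$ have dimensions at most $1$ and $1-\chi(S_0)$. The exact sequences of the pair give
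\[
2n\le1+\dim H_1(P\minus S_0;\Z_3)\le3-\chi(S_0).
\]
Thus $\chi_-(S)\ge2n-3$, contrary to the hypothesis.
\end{proof}

\begin{proposition}\label{P:qhs}
Let $N$ be a compact, connected, oriented $3$-manifold with non-empty boundary and $H_2(N;\Q)=0$, and let $a\in H_2(N;\Z_2)$. Then $N$ embeds in a rational homology sphere $M$ with $\norm a_M\ge\norm a_N$.
\end{proposition}

\begin{proof}
By Lemma~\ref{L:double} there are closed, connected, oriented manifolds $M\supset N$ with $\norm a_M\ge\norm a_N$. Choose one with $b_1(M)$ least, and suppose that $b_1(M)>0$. Since $H_1(M,M\minus N;\Q)\cong H^2(N;\Q)=0$, there is a knot $L\subset M\minus N$ representing twice a class of infinite order in $H_1(M;\Z)$. Let $E$ be its exterior. The kernel of $H_1(\partial E;\Q)\to H_1(E;\Q)$ is then spanned by the meridian, so $b_1(E)=b_1(M)$. A compressing disk for $\partial E$ would be bounded by the meridian and would give a sphere meeting $L$ once. This is impossible, since $L$ is zero mod $2$.

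Form $M'=E\cup P_n$ by gluing the longitude of $J_n$ to a longitude of $L$, where $2n-3>\norm a_N$. Then $b_1(M')=b_1(M)-1$. Since $\norm a_{M'}\le\norm a_N$, Lemma~\ref{L:splice} gives a norm-minimizing surface for $a$ in $M'$ that lies in $E$. The map $H_2(E;\Z_2)\to H_2(M';\Z_2)$ is injective, as its kernel is generated by $[\partial E]=0$. So this surface also represents $a$ in $M$. Hence $\norm a_{M'}\ge\norm a_M$, contradicting the choice of $M$.
\end{proof}

\subsection{Movies}

Let $\pi\co M\times I\to M$ be the projection. A \emph{movie} on an oriented surface $\Sigma$ is a sequence of diagrams of unoriented links in $\Sigma\times I$, related by isotopies of $\Sigma$, Reidemeister moves, births, deaths and saddles. A first Reidemeister move has \emph{sign} $+1$ if it adds a positive kink or removes a negative one, and sign $-1$ otherwise. We need a version of Kamada's normal form~\cite{Kam}.

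\begin{proposition}\label{P:movie}
After an isotopy of $F=F_h\subset M\times I$, there is a Heegaard splitting $M=U_0\cup(\Sigma\times[0,1])\cup U_1$ with the following properties. The part of $F$ over each handlebody $U_i$ projects homeomorphically to a union of disjoint properly embedded disks. The rest of $F$ is given by a movie on $\Sigma$ whose Morse moves occur in this order:
\begin{enumerate}
\item births, followed by saddles that merge components until a knot remains;
\item $h$ saddles, each taking a knot to a knot;
\item saddles that split components, followed by deaths.
\end{enumerate}
The signs of the first Reidemeister moves add up to $\pm e$.
\end{proposition}

\begin{proof}
Make $\pi|_F$ generic. Take the $U_i$ to be thin neighborhoods of the spines of a Heegaard splitting, chosen transverse to $\pi(F)$ and disjoint from its singular set. What remains is a link cobordism in $(\Sigma\times I)\times[0,1]$. As usual in codimension two, move its minima to the beginning and its maxima to the end, and represent its saddles by disjoint bands on a single link. These bands can be attached in any order, and sliding one over another is an isotopy of $F$.

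We now have a handle decomposition of $F$, in which the disks over $U_0$ and $U_1$ count as $0$-handles and $2$-handles. Attach first the bands of a spanning tree for the $0$-handles. Attach last the bands of a dual spanning tree for the $2$-handles, disjoint from the first tree. The other $h$ bands are attached to the boundary of a disk and produce a punctured $F_h$. As in the classification of surfaces, slides turn them into the standard presentation of a boundary sum of $h$ M\"obius bands. Then each takes a knot to a knot. General position gives the movie.

The vector field along $I$ projects to a section of the normal bundle of $F$. Its zeros are the branch points of $\pi|_F$, which are the first Reidemeister moves. Up to one overall sign, the index of a zero is the change in the blackboard framing; compare~\cite{CS}.
\end{proof}

\section{Matrix factorizations for diagrams on a surface}\label{S:mf}

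This section adapts constructions from \cite{KR1,KR2,Bal}. We work over $\F=\Z_2$, so that no signs or orientations are needed, and we write $[f,g]=fg+gf$.

Let $R$ be a polynomial ring over $\F$ with variables of degree $-2$. A \emph{factorization} of $W\in R$ is a graded free $R$-module with an endomorphism $d$ of degree $-3$ such that $d^2=W$. Chain maps, homotopies and tensor products are defined as for complexes. For a linear form $u$ and a quadratic form $q$, let
\[
K(u,q)=R\otimes\Lambda[\psi],\qquad \deg\psi=1,\qquad d=u\,\partial+q\,\psi ,
\]
where $\partial=\partial/\partial\psi$. This is a factorization of $uq$.

A \emph{retraction} of $(C,d)$ onto $(C',d')$ consists of degree $0$ chain maps $p\co C\to C'$ and $i\co C'\to C$ and a degree $3$ map $\eta\co C\to C$ with
\[
pi=1,\qquad 1+ip=[d,\eta],\qquad \eta i=0,\quad p\eta=0,\quad \eta^2=0 .
\]
We use the homological perturbation lemma in the following form (see \cite[Section 2.1]{Bal}). If $(d+\delta)^2=d^2$ and $\eta\delta$ is nilpotent, put $\Omega=\sum_{j\ge0}\delta(\eta\delta)^j$. Then
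\begin{equation}\label{E:hpl}
p+p\Omega\eta,\qquad i+\eta\Omega i,\qquad \eta+\eta\Omega\eta
\end{equation}
form a retraction of $(C,d+\delta)$ onto $(C',d'+p\Omega i)$.

\subsection{One-manifolds}

Let $s$ be a compact $1$-manifold with finitely many marked points, including its endpoints and at least one point on each circle. Assign a variable to each mark. To a segment between consecutive marks with variables $x$ and $y$, assign $K(x+y,\,x^2+xy+y^2)$, a factorization of $x^3+y^3$. Let $K(s)$ be the tensor product of these over the ring of all the variables, with $K(\emptyset)=\F$. We regard $K(s)$ as a factorization over the ring of \emph{boundary} variables only, and all maps are linear over that ring. Gluing $1$-manifolds corresponds to tensoring over the shared variables. Three standard facts will be used.

\begin{enumerate}
\item[(K1)] Deleting an interior mark, other than the only mark on a circle, gives a retraction of $K(s)$. Indeed, let $y$ be its variable, let $z$ be the next one, and let $\psi$ belong to the segment between them. Setting $y=z$ and $\psi=0$ is a surjective chain map whose kernel is contracted by $\psi/(y+z)$.
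\item[(K2)] A circle with one mark gives $K(0,x^2)$. This retracts onto its homology $\cA$, which has basis $\xi_+=\psi$ and $\xi_-=x\psi$, in degrees $1$ and $-1$.
\item[(K3)] Let $s$ and $s'$ each consist of $n$ arcs with no interior marks, with the same endpoints, and let $s\cup s'$ have $k$ circles. The dual of $K(u,q)$ is $K(u,q)$ with degrees lowered by $1$. So $\operatorname{Hom}(K(s),K(s'))$ is $K(s\cup s')$ with degrees lowered by $n$. Its homology is $\F$ in degree $k-n$ and vanishes in higher degrees.
\end{enumerate}

\subsection{Saddles and crossings}

Number four points cyclically around a disk, with variables $x_1,\dots,x_4$. Let $s_0$, $s_1$ and $s_\times$ be the pairs of segments that match them as $12|34$, $23|14$ and $13|24$. Put
\[
t=x_1+x_2+x_3+x_4,\quad u=x_1+x_2,\quad v=x_2+x_3,\quad w=u+v=x_1+x_3 .
\]
Then $\sum x_i^3=tQ+uvw$ for a quadratic form $Q$, and
\begin{equation}\label{E:three}
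\begin{aligned}
K(s_0)&\cong K(t,Q)\otimes K(u,vw),\\
K(s_1)&\cong K(t,Q)\otimes K(v,uw),\\
K(s_\times)&\cong K(t,Q)\otimes K(w,uv).
\end{aligned}
\end{equation}
To see the first isomorphism, use the generators $\zeta=\psi_{12}+\psi_{34}$ and $\psi=\psi_{12}$. These exhibit $K(s_0)$ as $K(t,q)\otimes K(u,q')$ with $tq+uq'=tQ+uvw$. Hence $q=Q+ur$ and $q'=vw+tr$ for a linear form $r$, and we conjugate by $1+r\zeta\psi$. The other two cases are the same. In each case, multiplication by the generator $\zeta$ of $K(t,Q)$ is multiplication by the sum of the two original generators.

By \eqref{E:three} we may identify the underlying modules of $K(s_0)$ and $K(s_1)$. Write $\tau\co K(s_0)\to K(s_1)$ for this identification, and let $\mu=\partial+w\psi$ act on the second factor. Direct calculation shows that $\mu$ is a chain map of degree $-1$, both from $K(s_0)$ to $K(s_1)$ and from $K(s_1)$ to $K(s_0)$, and that
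\begin{equation}\label{E:mu}
\mu^2=w,\qquad [d,\tau]=w\mu .
\end{equation}
We call $\mu$ the \emph{saddle map}.

Now let $D$ be a link or tangle diagram on an oriented surface. Choose disjoint small disks about the crossings. Mark the four points on the boundary of each, numbered so that $s_0$ is the usual $0$-smoothing, and add further marks outside the disks as needed. A \emph{state} $s$ is a $1$-manifold obtained by smoothing all the crossings. Its \emph{height} is
\[
|s|=\tfrac12\bigl(\#\{1\text{-smoothings}\}-\#\{0\text{-smoothings}\}\bigr).
\]
Let $C(D)=\bigoplus_sK(s)$ with differential $d+\delta$, where $\delta$ is the sum of the maps $\mu\co K(s_0)\to K(s_1)$ at the crossings. The \emph{total degree} on the summand $K(s)$ is the degree minus $2|s|$. Thus $d+\delta$ has total degree $-3$.

\begin{lemma}\label{L:virtual}
The factorization of a single crossing is homotopy equivalent to $K(s_\times)$, preserving total degree. Consequently $C(D)\simeq K(\widehat D)$, where $\widehat D$ is the abstract $1$-manifold underlying $D$, by an equivalence that commutes with maps supported outside the crossing disks.
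\end{lemma}

\begin{proof}
Omit the common factor $K(t,Q)$. The cone of $\mu$ has basis $1_0,\psi_0,1_1,\psi_1$. For $y=v\psi_0+\psi_1$ we have
\[
(d+\mu)y=uv\,1_0,\qquad (d+\mu)1_0=wy,\qquad (d+\mu)\psi_0=u\,1_0+1_1 .
\]
So $y$ and $1_0$, of total degrees $0$ and $1$, span a copy of $K(w,uv)$. The elements $\psi_0$ and $u1_0+1_1$ span a contractible complement. Tensoring these equivalences gives the second statement.
\end{proof}

In particular, a diagram of a $k$-component link has homology $\cA^{\otimes k}$. This has a unique non-zero \emph{top class} in total degree $k$ and a unique non-zero \emph{bottom class} in total degree $-k$.

\begin{lemma}\label{L:merge}
Extend $s_0$ and $s_1$ by the same segments, so that one becomes an arc and the other an arc and a circle. Retract their factorizations onto $K(\alpha)$ and $K(\alpha)\otimes\cA$, where $\alpha$ is a single segment. If $\mu\co K(s_0)\to K(s_1)$ merges, its restriction to $K(\alpha)\otimes\xi_+$ is the identity. If it splits, its component in $K(\alpha)\otimes\xi_-$ is the identity.

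Consequently, for link diagrams, a saddle that merges two components preserves the top class, and one that splits a component preserves the bottom class.
\end{lemma}

\begin{proof}
The component in question is a degree $0$ chain endomorphism of $K(\alpha)$, and hence is $0$ or $1$. The other component has degree $-2$, so its matrix entries are linear forms. If the first were $0$, then setting the boundary variables to zero would make the differential of the cone vanish, leaving homology of dimension $6$. But the cone is equivalent to $K(\alpha)$ by Lemma~\ref{L:virtual}, so that dimension is $2$. The last statement follows by closing up the arc and applying Lemma~\ref{L:virtual}.
\end{proof}

\section{Genus bounds from factorizations}\label{S:cost}

\subsection{Cost and level}

Let $s$ and $s'$ be marked $1$-manifolds, properly embedded in a compact surface $B$, with the same endpoints. A \emph{cobordism} between them is an embedded surface $\Gamma\subset B\times[0,1]$ with bottom $s$, top $s'$ and sides $\partial s\times[0,1]$. It may be non-orientable and may have closed components. Following~\cite{BN1}, put $\deg\Gamma=\chi(\Gamma)-\frac12\#\partial s$.

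\begin{definition}
Let $\Gamma$ have components $\Gamma_j$, running from $s_j$ to $s_j'$. An \emph{elementary map carried by $\Gamma$} is a tensor product of non-zero homogeneous maps $f_j\co K(s_j)\to K(s'_j)$, which need not be chain maps. Its \emph{cost} is
\[
\sum_j\max\{0,\ \deg f_j-\deg\Gamma_j\}.
\]
A map $K(s)\to K(s')$ has \emph{cost at most $k$} if it is a finite sum of elementary maps of cost at most $k$, possibly carried by different cobordisms. For $k<0$ this means that the map is zero.
\end{definition}

Cost is subadditive under composition and under gluing side by side. Indeed, a component of the glued cobordism is a union of components of the two original ones. Both the degrees of these cobordisms and the degrees of their maps add, and the function $\max\{0,\cdot\}$ is subadditive.

The following maps have cost $0$:
\begin{itemize}
\item the identity, multiplication by a variable, and the maps $i$ and $p$ of (K1), carried by a product or by the trace of an isotopy;
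\item the saddle map, carried by a saddle;
\item the maps $\F\to K(S^1)$ given by $\xi_\pm$, and the two coefficient maps $K(S^1)\to\F$ from (K2), carried by disks.
\end{itemize}
Multiplication by a generator $\psi$ has cost at most $1$, as does $\tau$, which is carried by a saddle. The homotopies $\eta$ of (K1) and (K2) are carried by products and have cost at most $3$. This is the source of the constant in Theorem~\ref{T:main}.

\begin{definition}
Consider finite direct sums $\bigoplus_\alpha K(s_\alpha)$ in which each summand has a height $|\alpha|\in\frac12\Z$ and a grading shift that defines its total degree. A map between two such sums has \emph{level at most $\ell$} if each of its entries $\alpha\to\beta$ has cost at most
\[
3\bigl(|\beta|-|\alpha|+\ell\bigr).
\]
Costs are always computed without the grading shifts. Such a sum is \emph{admissible} if it has a differential $d+\delta$ of total degree $-3$, with $(d+\delta)^2=d^2$, in which $\delta$ has level at most $-1$. Two admissible sums are \emph{equivalent} if there are mutually inverse homotopy equivalences between them of total degree $0$ and level at most $0$.
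\end{definition}

Level is subadditive under composition and tensor product. In an admissible sum, $\delta$ raises height by at least $1$. The sum $C(D)$ is admissible. We check that the simplifications of Bar-Natan~\cite{BN2} respect levels.

\begin{lemma}\label{L:simplify}
Let $C$ be an admissible sum in a disk. Each of the following operations produces an equivalent admissible sum.
\begin{enumerate}
\item Apply \textup{(K1)} to one summand, or apply \textup{(K2)} to an innermost circle, replacing one summand by two of the same height. The entries of the new $\delta$ that raise height by $1$ are those of $p\delta i$.
\item Delete two summands $\alpha,\beta$ with $|\beta|=|\alpha|+1$ for which $s_\alpha$ and $s_\beta$ are isotopic and $\delta_{\alpha\to\beta}$ is the identity. The new entries are $\delta_{\alpha'\to\beta'}+\delta_{\alpha\to\beta'}\delta_{\alpha'\to\beta}$.
\end{enumerate}
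\end{lemma}

\begin{proof}
In (1), the maps $i$ and $p$ have level at most $0$, and $\eta$ preserves height and has level at most $1$. So $\eta\delta$ is nilpotent and has level at most $0$. It follows that $\Omega$ has level at most $-1$, and that the two chain maps in \eqref{E:hpl} have level at most $0$.

In (2), include the entry $\alpha\to\beta$ in the unperturbed differential, and let $\delta'$ be the rest of $\delta$. Retract onto the other summands, taking $\eta$ to be the identity from $\beta$ to $\alpha$. This has cost $0$ and lowers height by $1$, so it again has level at most $1$. Since $\eta\delta'\eta=0$, we conclude from \eqref{E:hpl} as before.
\end{proof}

\subsection{Reidemeister moves}

\begin{proposition}\label{P:reid}
Let $D$ and $D'$ be the tangle diagrams in a disk before and after a Reidemeister move. There is a homotopy equivalence $C(D)\to C(D')$ of total degree $0$. It has level at most $\epsilon/2$ for a first move of sign $\epsilon$, and level at most $0$ for a second or third move.
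\end{proposition}

\begin{proof}
In each case we first remove all interior marks and circles by Lemma~\ref{L:simplify}(1). Lemma~\ref{L:merge} then supplies identity entries, which we cancel by Lemma~\ref{L:simplify}(2).

For a positive kink the circle lies in the state of height $-\frac12$, and only its $\xi_-$ summand survives. For a negative kink it lies in the state of height $\frac12$, and only its $\xi_+$ summand survives. So a kink of sign $\epsilon$ is equivalent to an arc at height $-\epsilon/2$ with no shift of total degree. The identity map to this arc from an arc at height $0$ has level at most $\epsilon/2$, and its inverse has level at most $-\epsilon/2$.

For the two-crossing tangle of the second move, one state of height $0$ contains a circle. Its $\xi_-$ summand cancels the state of height $-1$, and its $\xi_+$ summand cancels the state of height $1$. What remains is the crossingless tangle at height $0$.

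Every third move follows from second moves and the braid relation $\sigma_1\sigma_2\sigma_1=\sigma_2\sigma_1\sigma_2$, where $\sigma_i$ has the trivial braid as its $0$-smoothing. Write $E_i$ for its $1$-smoothing. Among the states of $\sigma_1\sigma_2\sigma_1$, only $101$ contains a circle. The entries from $100$ and from $001$ to its $\xi_-$ summand are identities, as is the entry from its $\xi_+$ summand to $111$. Cancel $001$ against the $\xi_-$ summand, and then the $\xi_+$ summand against $111$. The states $000$, $100$, $010$, $110$, $011$ remain, and they form
\begin{equation}\label{E:five}
K(1)\longrightarrow K(E_1)\oplus K(E_2)\longrightarrow K(E_1E_2)\oplus K(E_2E_1)
\end{equation}
at heights $-\frac32,-\frac12,\frac12$. There may also be entries that raise height by $2$. Each of the six entries that raise height by $1$ is a saddle map between two distinct arcs, composed with the equivalences (K1). This includes the new entry $100\to011$, which equals the old entry $001\to011$. None of the six is null-homotopic, because closing each arc to a separate circle turns it into a merge, which is non-zero on homology.

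By symmetry, $\sigma_2\sigma_1\sigma_2$ reduces to a differential of the same description on the same graded module. By (K3), corresponding entries among the six are homotopic. Let $\kappa$ be the sum of six such homotopies, each of degree $2$. After conjugating one differential by $1+\kappa$, the two agree except in the entries that raise height by $2$. The differences of those entries are cycles of degree $1$. The closure of the two matchings involved is a single circle, so by (K3) these cycles are the boundaries of maps of degree $4$. Let $\kappa'$ be the sum of these maps. Conjugating by $1+\kappa'$ makes the differentials equal.

It remains to see that $\kappa$ and $\kappa'$ have level at most $0$; the same then holds for $1+\kappa$, $1+\kappa'$ and their inverses. An entry of $\kappa'$ is carried by a disk of degree $-2$, so it has cost at most $6$, as required. An entry of $\kappa$ is a sum of maps $f_1\otimes f_2$, with $f_1$ carried by a saddle on two arcs and $f_2$ by a product on the third. The degrees of the generators force $\deg f_1\le2$ and $\deg f_2\le1$. So $(\deg f_1,\deg f_2)$ is $(2,0)$ or $(1,1)$, and the cost is $3$ in both cases.
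\end{proof}

\subsection{Non-orientable bands}

The next map plays the role of Ballinger's non-orientable cobordism map~\cite{Bal}. It is built from the homotopy that slides a basepoint through a crossing, for which see \cite{HN}; Nahm~\cite{Nahm} has also applied that homotopy to non-orientable surfaces.

\begin{proposition}\label{P:band}
Let $D$ and $D'$ be knot diagrams on $\Sigma$ that differ by a saddle. There is an isomorphism of complexes $G\co C(D)\to C(D')$ of total degree $0$ and level at most $1$. The cobordisms that carry it are products outside the crossing disks and the disk of the saddle.
\end{proposition}

\begin{proof}
Write $C(D)=C(T)\otimes K(s_0)$ and $C(D')=C(T)\otimes K(s_1)$, where $T$ is the tangle outside the disk of the saddle. Since both diagrams are knots, a strand of $T$ joins the endpoints $1$ and $3$.

For each step along this strand, from a mark with variable $x$ to one with variable $y$, there is an operator $\theta$ on $C(T)$ with $[d+\delta,\theta]=x+y$. On a segment, take multiplication by its generator $\psi$. For a passage through a crossing between its points $1$ and $3$, take the backward map $\mu\co K(s_1)\to K(s_0)$ at that crossing, extended by zero; this works by \eqref{E:mu}. For a passage between its points $2$ and $4$, add multiplication by $\zeta$ to the backward map.

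These operators commute with one another and have square zero. Each has total degree $1$ and level at most $1$, since a multiplication has cost at most $1$ and preserves height, while a backward saddle has cost $0$ and lowers height by $1$. Their sum $\Theta$ therefore has level at most $1$ and satisfies
\[
[d+\delta,\Theta]=x_1+x_3=w,\qquad \Theta^2=0 .
\]
Put $G=1\otimes\tau+\Theta\otimes\mu$. By \eqref{E:mu}, its commutator with the differential is $w\mu+w\mu=0$. If we identify the two modules by $\tau$, then $G^2=1+\Theta^2\otimes\mu^2=1$, so $G$ is invertible. Both of its terms have total degree $0$ and level at most $1$.
\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{S:proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
We must show that $\norm a\le3(h-|e|/2)$. Present $F$ as in Proposition~\ref{P:movie}. Reflecting $I$ changes all crossings and leaves $\pi(F)$ unchanged. So we may assume that the signs of the first Reidemeister moves add up to $-|e|$.

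Assign a chain map to each step of the movie. For a Reidemeister move use Proposition~\ref{P:reid}, tensored with the identity outside the disk of the move. For a change of marks use (K1). For a birth insert $\xi_+$, and for a death take the coefficient of $\xi_-$. For a merging or splitting saddle use $\mu$. For each of the $h$ middle saddles use Proposition~\ref{P:band}, and after the last of these multiply once by the variable of a mark. The first and last diagrams $s$ and $s'$ have no crossings, so they have height $0$. The composite
\[
\Phi\co K(s)\to K(s')
\]
has level at most $h-|e|/2$, and hence cost at most $3(h-|e|/2)$.

Treat the disks over $U_0$ as births and the disks over $U_1$ as deaths. This gives maps $\iota\co\F\to K(s)$ and $\varepsilon\co K(s')\to\F$, and we claim that $\varepsilon\Phi\iota\ne0$. The element $\iota(1)$ represents the top class. This class is preserved by births, by merges (Lemma~\ref{L:merge}), and by homotopy equivalences of total degree $0$, including the maps $G$. For a knot, multiplication by a variable takes the top class to the bottom class. The bottom class is preserved by equivalences, splits and deaths, and $\varepsilon$ sends it to $1$. This proves the claim.

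Expand $\Phi$ as a sum of composites of elementary maps, one for each step of the movie. Some term $f$ has $\varepsilon f\iota\neq0$. Stack the cobordisms that carry its factors in $\Sigma\times[0,1]$, and add the disks in $U_0$ and $U_1$. The result is a closed embedded surface $S\subset M$. Each component $S_j$ carries a homogeneous map $\F\to\F$. The product of these maps is non-zero, so each has degree $0$. The disks have cost $0$, and subadditivity of cost gives
\[
\chi_-(S)=\sum_j\max\{0,\ 0-\chi(S_j)\}\le3(h-|e|/2).
\]

Finally, let $U\subset\Sigma\times[0,1]$ be the union of the tubes swept out by the crossing disks and the balls in which the moves take place. The surface $S$ coincides with $\pi(F)$ outside $U$. Since $U$ is a regular neighborhood of a graph, $H_2(U;\Z_2)=0$. Therefore $S$ represents $a$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:cob}]
The knot $J_n$ is slice. The exterior of a concordance to the unknot is a homology cobordism from $P_n$ to a solid torus, and it is a product on the boundary. Glue two copies of it so that the solid tori form $\RP^3$. The other end is a manifold $M=P_n\cup P_n$ homology cobordant to $\RP^3$. Since $H_2(P_n;\Z_2)=0$, Lemma~\ref{L:splice} shows that the non-zero class in $M$ has norm at least $2n-3$. Now apply Theorem~\ref{T:main} with $2n-3\ge3k$.
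\end{proof}

\section{\texorpdfstring{Embeddings in $M\times I$ versus embeddings in $M$}{Embeddings in M x I versus embeddings in M}}\label{S:example}

To prove Theorem~\ref{T:example} we build the $3$-manifold around the projection of the surface. The triple points of the projection are arranged so that every way of resolving them loses Euler characteristic.

\subsection{The construction}

Take two copies $B_1,B_2$ of the cube $[-1,1]^3$, and a small round disk about the center of each face. Call these disks $X,\bar X,Y,\bar Y,Z,\bar Z$, where $X$ lies in the face $x=1$, $\bar X$ lies in the face $x=-1$, and so on. Within each cube, glue $X$ to $Y$ and $\bar X$ to $\bar Y$ by
\begin{equation}\label{E:glue1}
(1,y,z)\sim(z,1,-y),\qquad (-1,y,z)\sim(-z,-1,y).
\end{equation}
Glue the disks $Z$ and $\bar Z$ of $B_1$ to those of $B_2$ by
\begin{equation}\label{E:glue2}
(x,y,1)\sim(-x,y,1),\qquad (x,y,-1)\sim(x,-y,-1).
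\end{equation}
All six gluings reverse the boundary orientations, so the result is an oriented handlebody $V$. The three coordinate squares in each cube fit together to form a properly immersed surface $F_V$ in $V$. It consists of six squares glued along twelve arcs, so $\chi(F_V)=-6$.

Declare the square $\{x=0\}$ to lie above $\{z=0\}$, and $\{z=0\}$ to lie above $\{y=0\}$. The maps \eqref{E:glue1} take $\{z=0\}$ to $\{x=0\}$ and $\{y=0\}$ to $\{z=0\}$, while the maps \eqref{E:glue2} preserve $\{x=0\}$ and $\{y=0\}$. So $F_V$ is connected, and the order of the sheets is consistent along every double curve.

The squares meet the boundary of a cube in an octahedral graph, whose vertices we name by the six disks. The gluings \eqref{E:glue1} join its twelve edges into four strands running from $Z$ to $\bar Z$:
\begin{equation}\label{E:strands}
\begin{array}{llll}
\text{strand }1\colon & ZX, & YX, & Y\bar Z;\\
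\text{strand }2\colon & ZY, & X\bar Y, & \bar X\bar Z;\\
\text{strand }3\colon & Z\bar X, & \bar Y\bar X, & \bar Y\bar Z;\\
\text{strand }4\colon & Z\bar Y, & \bar XY, & X\bar Z.
\end{array}
\end{equation}
At both ends, \eqref{E:glue2} joins strands $1,2,3,4$ of $B_1$ to strands $3,2,1,4$ of $B_2$, respectively. Thus $\partial F_V$ consists of four disjoint curves $c_1,\dots,c_4$ in $\partial V$, where $c_i$ contains strand $i$ of $B_1$. Let $A_i\subset\partial V$ be a thin annular neighborhood of $c_i$. Each of the six gluing disks meets these annuli in four spanning arcs.

By a \emph{M\"obius cap} on an annulus we mean a solid torus attached so that the annulus winds twice around it and its core bounds a M\"obius band. Take $m$ copies $V_1,\dots,V_m$ of $V$. For $j<m$, glue the annulus $A_3$ of $V_j$ to the annulus $A_1$ of $V_{j+1}$, matching cores and reversing orientation. Attach M\"obius caps to $A_1$ of $V_1$ and to $A_3$ of $V_m$. Attach a $2$-handle along each copy of $A_4$. Along the copies of $A_2$, attach either $2$-handles, to obtain a manifold $N_1$, or M\"obius caps, to obtain a manifold $N_2$.

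In both cases the copies of $F_V$, the M\"obius bands and the cores of the $2$-handles form a closed, connected, non-orientable immersed surface $F$. Let $a$ be its class. We have $\chi(F)=-4m$ in $N_1$ and $\chi(F)=-5m$ in $N_2$.

\begin{lemma}\label{L:lift}
For $k=1,2$, the surface $F$ lifts to an embedding in $N_k\times I$ with $e=0$. Moreover, $H_2(N_2;\Q)=0$.
\end{lemma}

\begin{proof}
We need a function $F\to(0,1)$ that is larger on the upper sheet at every double point. Such a function exists over a neighborhood of each point of $N_k$, and the condition is convex. So a partition of unity on $N_k$ gives one globally. The vector field along $I$ is nowhere tangent to the lift, so $e=0$.

By the Mayer--Vietoris sequence, $H_2(N_2;\Q)$ consists of the combinations of cores of the gluing annuli that vanish in the homology of every piece. The M\"obius caps force the coefficients of the curves $c_2$ to vanish. With suitable orientations, the curves $c_1,c_3,c_4$ have intersection numbers $(1,2,0)$, $(1,0,2)$ and $(1,-1,-1)$ with the disks $Z,X,\bar X$ of $B_1$. They are therefore independent in $H_1(V;\Q)$, and all the other coefficients vanish.
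\end{proof}

\subsection{Counting curves}

Take $w_i$ parallel copies of $c_i$ in $A_i$. In each gluing disk, join their endpoints in pairs by disjoint arcs, none of which has both ends on the same spanning arc. This determines a family of disjoint closed curves on the boundary of each cube $B_j$; let $n_j$ be their number. Put
\[
p=w_1+w_3,\qquad r=w_2+w_4 .
\]

\begin{lemma}\label{L:count}
If all the $w_i$ are odd, then $n_1+n_2\le3p+2r-6$.
\end{lemma}

\begin{proof}
Suppose first that every $w_i$ equals $1$, so that we must show $n_1+n_2\le4$. The curves on a cube are obtained by smoothing the six vertices of the octahedral graph. Color the regions where $xyz>0$ black. Call them $o_1,o_2,o_3,o_4$, with signs $(+,+,+)$, $(-,-,+)$, $(+,-,-)$ and $(-,+,-)$. Each disk touches two of them:
\[
Z\colon o_1o_2,\quad \bar Z\colon o_3o_4,\quad X\colon o_1o_3,\quad Y\colon o_1o_4,\quad \bar X\colon o_2o_4,\quad \bar Y\colon o_2o_3 .
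\]
Let $\cT$ be the graph with vertices $o_i$ whose edges are the disks where the smoothing joins the black regions. The curves form the boundary of a regular neighborhood of $\cT$.

Every gluing in \eqref{E:glue1} and \eqref{E:glue2} changes the sign of $xyz$. So of two disks that are glued together, exactly one is an edge. In particular, $\cT$ has exactly one edge from $o_1$ to $\{o_3,o_4\}$ and exactly one from $o_2$ to $\{o_3,o_4\}$. There are four possibilities.
\begin{itemize}
\item If neither $Z$ nor $\bar Z$ is an edge, $\cT$ is a forest with two components, and there are two curves.
\item If only $Z$ is an edge, there are at most three curves.
\item If only $\bar Z$ is an edge, $\cT$ is a tree, and there is one curve.
\item If both are edges, $\cT$ is connected with one cycle, and there are two curves.
\end{itemize}
Each of $Z$ and $\bar Z$ is an edge in exactly one of the two cubes. Hence $n_1+n_2\le4$.

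Now suppose that some $w_i$ exceeds $1$. We show that each cube has $n\le\frac32p+r-3$ curves. The cubes differ only by the exchange of $w_1$ and $w_3$, so it suffices to treat $B_1$. Each curve follows a closed path without backtracking in the octahedral graph, and so uses at least three edges. Edges are used $3(p+r)$ times in all. Thus $n\le p+r$, which settles the case $p\ge6$. Three cases remain.

\emph{Case $p=4$.} We must exclude $n=p+r$. In that event every curve is a triangle, and at each of its vertices a triangle uses one edge from each pair of opposite edges. By \eqref{E:strands}, this gives $w_1+w_3=w_2+w_4$ at $Z$ and $w_1+w_4=w_1+w_2$ at $X$. Then $w_2=2$, which is not odd.

\emph{Case $p=2$, $r=4$.} One of the strands $2$ and $4$ has weight $3$, and the other nine edges have weight $1$. The three edges of the heavy strand are pairwise disjoint, so each curve uses at least two of the other nine. Hence $n\le4$, as required.

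\emph{Case $p=2$, $r\ge6$.} The edges of strands $2$ and $4$ form the hexagon with successive vertices $Z,Y,\bar X,\bar Z,X,\bar Y$. Give these edges length $1$. Give the two long diagonals $XY$ and $\bar X\bar Y$ length $3$, and give the other four edges length $4$. Every closed path without backtracking then has length at least $6$. The total length of the curves is $3r+22$. So $n\le(3r+22)/6<r+1$, and $n\le r$ as required.
\end{proof}

\begin{proposition}\label{P:norm}
We have $\norm a_{N_1}\ge6m$ and $\norm a_{N_2}\ge7m$.
\end{proposition}

\begin{proof}
After compressions and an isotopy, a norm-minimizing surface meets every gluing annulus in parallel copies of its core. Among such norm-minimizing surfaces, choose $S$ with the fewest of these circles. A spanning arc of an annulus is properly embedded in $N_k$ and meets $F$ once. So every annulus contains an odd number of circles.

Compress $S$ so that it meets the gluing disks only in arcs. No arc has both ends on one spanning arc. Otherwise an outermost such arc would guide an isotopy that merges two adjacent circles in an annulus into an inessential one. A compression would remove that circle, contradicting the choice of $S$. Discard any component of $S$ that lies within a cube, a $2$-handle or a M\"obius cap, since it is null-homologous.

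Lemma~\ref{L:count} now applies in each copy of $V$. The part of $S$ in $B_j$ has Euler characteristic at most $n_j$. The curves on each cube contain $3(p+r)$ arcs lying in its disks, and these $6(p+r)$ arcs are glued in pairs. Hence
\[
\chi(S\cap V)\le n_1+n_2-3(p+r)\le-6-w_2-w_4 .
\]
A $2$-handle along $A_i$ contributes at most $w_i$ to $\chi(S)$. A M\"obius cap contributes at most $0$, since the core of its annulus bounds no disk in it. Each copy of $V$, with the pieces attached along its $A_2$ and $A_4$, thus contributes at most $-6$ in $N_1$, and at most $-6-w_2\le-7$ in $N_2$. Since $\chi_-(S)\ge-\chi(S)$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:example}]
Lemma~\ref{L:lift} gives embeddings $F_{4m+2}\subset N_1\times I$ and $F_{5m+2}\subset N_2\times I$ with $e=0$. For (1), let $M$ be the double of $N_1$, and combine Lemma~\ref{L:double} with Proposition~\ref{P:norm}. For (2), let $M$ be the rational homology sphere containing $N_2$ that is given by Proposition~\ref{P:qhs}, and apply Proposition~\ref{P:norm} again.
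\end{proof}

\end{document}
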